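\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Factorization of Finite Cyclic Groups $\Z_M$]{Factorization of Finite Cyclic Groups $\Z_M$: Szab\'o Shifts, Szab\'o Pairs and the Range of Sands' Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sands conjectured that in every factorization $A\oplus B=\Z_M$ one factor lies in a coset of a proper subgroup. Szab\'o constructed counterexamples, and Dai showed that there are no others when $M=(pqr)^2$ and $|A|=|B|$. We treat arbitrary $M$. We give a procedure, made of shifts of Szab\'o's kind, that produces every factorization of $\Z_M$ exactly once. We extend the notion of a Szab\'o pair to all $M$ and prove that every counterexample is such a pair as soon as one of $|A|,|B|$ has at most three prime factors. This fails for all other cardinalities.

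Counterexamples of given cardinalities exist if and only if both cardinalities have at least three prime factors. This determines the cyclic groups that satisfy Sands' conjecture. It also proves Tijdeman's conjecture for tiles whose size has two prime factors, answering a question of Coven and Meyerowitz.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Two subsets $A,B$ of $\Z_M$ form a \emph{factorization}, written
$$A\oplus B=\Z_M,$$
when $(a,b)\mapsto a+b$ is a bijection from $A\times B$ onto $\Z_M$. Tilings of $\Z$ by translates of a finite set are periodic (see \cite{Newman}), so describing them amounts to describing these factorizations. Throughout, $M>1$, and $\omega(m)$ is the number of distinct primes dividing $m$. A factorization has \emph{full rank} if neither factor lies in a coset of a proper subgroup.

\smallskip

If $B\subseteq p\Z_M$, then each residue class of $A$ modulo $p$, together with $B$, gives a factorization of a smaller group. Thus the following theorem of Sands \cite{Sands} allows an induction on $M$:
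\begin{center}
\emph{If $\omega(M)\le2$, then $\Z_M$ has no factorization of full rank.}
\end{center}
Sands conjectured that the hypothesis on $M$ is unnecessary. Tijdeman \cite{Tijdeman} made a corresponding conjecture for the integers:
\begin{center}
\emph{If $A$ is finite, $A\oplus T=\Z$, $0\in A\cap T$ and $\gcd(A)=1$,\\ then $T\subseteq p\Z$ for some prime $p$ dividing $|A|$.}
\end{center}
He proved it when $|A|$ is a prime power. Both conjectures are false in general. Szab\'o \cite{Szabo} started from a subgroup and a box of coset representatives, and slid disjoint columns of the subgroup in different directions; see also \cite{LS}. Coven and Meyerowitz \cite{CM} left open whether Tijdeman's conjecture holds when $\omega(|A|)=2$.

\smallskip

For $M=(pqr)^2$, {\L}aba and Londner \cite{LL1,LL2,LL3} proved the Coven--Meyerowitz condition (T2) and classified the factorizations in terms of fiber shifts and reductions to smaller groups. Dai \cite{Dai} then proved:
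\begin{center}
\emph{The full-rank factorizations of $\Z_{(pqr)^2}$ with $|A|=|B|=pqr$\\ are exactly the Szab\'o pairs.}
\end{center}
He conjectured, without fixing a formulation for general $M$, that Szab\'o's construction accounts for every failure of Sands' conjecture. This suggests the following problem.

\medskip
\noindent\textbf{Problem 1.} \emph{Describe the full-rank factorizations of $\Z_M$ for arbitrary $M$. For which cardinalities do they exist, and for which are they all Szab\'o pairs?}
\medskip

Recently Prajapati \cite{Prajapati} gave a proof of (T2) for all integer tiles. (A second proof, by C.~Li et al., is reported in \cite{KMMS}; we have not seen it.) The central step of \cite{Prajapati} says that if $\Phi_p$ divides the polynomial of one factor, then the residue classes modulo $p$ of the other factor can be moved independently. That paper does not address Problem~1, but this step is our starting point. We prove it in a more general form, so that nothing below depends on these preprints.

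\subsection{Main results}

Write $M=\prod_p p^{n_p}$. Let $e_p\in\Z_M$ be congruent to $1$ modulo $p^{n_p}$ and to $0$ modulo $M/p^{n_p}$. A \emph{position} is a pair $(p,\ell)$ with $p\mid M$ prime and $0\le\ell<n_p$. Each $z\in\Z_M$ has a unique expansion
$$z=\sum_{(p,\ell)}d_{p,\ell}(z)\,p^\ell e_p,\qquad 0\le d_{p,\ell}(z)\le p-1,$$
and we call $d_{p,\ell}(z)$ the \emph{digit} of $z$ at $(p,\ell)$. Let $H_{p,\ell}$ be the subgroup generated by $p^\ell e_p$. For a set $S$ of positions, let $E_S$ consist of the elements whose digits vanish outside $S$. Clearly $E_S\oplus E_{S^c}=\Z_M$.

\begin{defi}\label{def-shift}
Let $A\oplus B=\Z_M$. A function $c:B\to\{0,1,\ldots,p-1\}$ is \emph{admissible at $(p,\ell)$} if
$$c(b)=c(b')\quad\text{whenever}\quad b-b'\in A-A+H_{p,\ell}.$$
The corresponding \emph{Szab\'o shift of $B$} replaces $B$ by $\{b+c(b)p^\ell e_p: b\in B\}$. Shifts of $A$ are defined by exchanging $A$ and $B$.
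\end{defi}

To choose an admissible function is to choose one digit, freely, for each connected component of an explicit graph on $B$. Our first theorem parametrizes all factorizations by such choices.

\begin{theo}\label{thm-all}
Fix any ordering of the positions. Choose a set $S$ of positions and start from $(A,B)=(E_S,E_{S^c})$. At each position in turn, apply to the current pair a Szab\'o shift of $B$ if the position is in $S$, and a Szab\'o shift of $A$ if it is not.

Every pair obtained is a factorization of $\Z_M$. Every factorization of $\Z_M$ is the final pair for exactly one choice of $S$ and of the admissible functions. It has full rank if and only if the function chosen at $(p,0)$ is nonconstant for every prime $p\mid M$.
\end{theo}

So Dai's conjecture is true for all $M$ if Szab\'o's operation may be iterated. Szab\'o's own examples use a single round of shifts on disjoint pieces. The next definition carries that form over to general $M$. For $M=(pqr)^2$ it reduces to the definition in \cite{Dai}; see Corollary~\ref{cor-three} and the paragraph after it.

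\begin{defi}\label{def-pair}
A pair $(A,B)$ of subsets of $\Z_M$ is a \emph{Szab\'o pair} if there are distinct primes $p,q,r$ dividing $M$ and a set $B^\circ$ with the following properties.
\begin{itemize}
\item[(I)] $B^\circ\subseteq pqr\Z_M$ and $A\oplus B^\circ=\Z_M$.
\item[(II)] $B^\circ$ is the disjoint union of a nonempty set $D_0$ and sets $D_{t,i}$, where $t\in\{p,q,r\}$ and $1\le i\le t-1$. For each $t$, some $D_{t,i}$ is nonempty.
\item[(III)] $A+D_{t,i}+e_t=A+D_{t,i}$ for all $t$ and $i$.
\item[(IV)] $B$ is a translate of $D_0\cup\bigcup_{t,i}(D_{t,i}+ie_t)$.
\end{itemize}
\end{defi}

\begin{theo}\label{thm-three}
Let $M$ be arbitrary. Let $A,B\subseteq\Z_M$, neither contained in a coset of a proper subgroup, and suppose that $\omega(|A|)\le3$. Then $A\oplus B=\Z_M$ if and only if $(A,B)$ or $(B,A)$ is a Szab\'o pair. In that case $\omega(|A|)=3$.
\end{theo}

This covers all factorizations of $\Z_{p^aq^br^c}$, and all tilings of $\Z$ by a set whose size has at most three prime factors, whatever the period. The range cannot be enlarged by even one pair of cardinalities.

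\begin{theo}\label{thm-four}
Let $m,n$ be positive integers with $k=\min(\omega(m),\omega(n))\ge3$. There is a factorization $A\oplus B=\Z_{mn}$ with $|A|=m$ and $|B|=n$ such that, for every $d\mid mn$ with $\omega(d)<k$, both $A-A$ and $B-B$ contain an element coprime to $d$. It has full rank. If $k\ge4$, neither $(A,B)$ nor $(B,A)$ is a Szab\'o pair.
\end{theo}

Together, the last two theorems give the exact range of the conjectures of Sands and Tijdeman. The existence half of the next corollary is essentially due to Szab\'o \cite{Szabo}.

\begin{coro}\label{cor-sands}
\leavevmode
\begin{itemize}
\item[(i)] Let $mn>1$. A full-rank factorization of $\Z_{mn}$ with $|A|=m$ and $|B|=n$ exists if and only if $\omega(m)\ge3$ and $\omega(n)\ge3$.
\item[(ii)] Sands' conjecture holds for $\Z_M$ if and only if $M$ divides a number of the form $p^aq^br$, $p^aqrs$ or $pqrst$, where $p,q,r,s,t$ are distinct primes.
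\item[(iii)] Tijdeman's conjecture holds whenever $\omega(|A|)\le2$.
\end{itemize}
\end{coro}

The method also yields two statements about the periodic pieces of a factorization.

\begin{coro}\label{cor-periodic}
Let $A\oplus B=\Z_M$.
\begin{itemize}
\item[(i)] For each prime $p\mid M$ there is an element $h$ of order $p$ such that, after exchanging $A$ and $B$ if necessary, $A$ has a partition into $A_0,\ldots,A_{p-1}$ with $A_i+B=A_0+B+ih$ for all $i$.
\item[(ii)] If $\omega(M)\le6$, then $A$ or $B$ contains a coset of a subgroup of prime order.
\end{itemize}
\end{coro}

Part (i) gives Haj\'os' quasi-periodicity conjecture for cyclic groups, recorded as open in \cite{LS}. Part (ii) is the property (IKP2) of Bruce and {\L}aba \cite{BL}. They obtained it for two primes, and for three primes with exponents at most two, and they gave counterexamples with eight or more primes.

Our descriptions are recursive, as is the one that follows from Sands' theorem. In Theorem~\ref{thm-all} the admissible functions depend on the earlier choices, and Definition~\ref{def-pair} refers to a factorization with one factor inside a subgroup. We do not give a list in closed form for general $M$. Such a list would have to include the integer cube tilings of \cite{BL} in every dimension.

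\subsection{Approach and key ideas}

Each position $(p,\ell)$ belongs to one of the two factors, namely the one whose polynomial is divisible by $\Phi_{p^{\ell+1}}$. We first show that if it belongs to $A$, then the classes of $B$ modulo $p^{\ell+1}$ can be moved independently by elements of $H_{p,\ell}$ (Proposition~\ref{prop-main}\,(i)). The case $\ell=0$ is Prajapati's \cite{Prajapati}. Our proof uses his two ideas: a zero--one matrix consisting of a row or a column, and a reduction modulo $p$ that excludes one of the two. For $\ell=n_p-1$, the row--column alternative corresponds to the splitting lemma of {\L}aba and Londner \cite{LL4}.

With all positions available, digits can be erased one at a time, which gives Theorem~\ref{thm-all}. We also get a sharper form of Sands' divisor criterion (Proposition~\ref{prop-crit}), analogous to Keller's condition for cube tilings \cite{Keller}. It restricts how the residues of $A$ and $B$ modulo the primes can depend on the digits. When $\omega(|A|)\le3$, only Szab\'o's pattern survives (Proposition~\ref{prop-main}\,(ii)). Restrictions of the same form define the process functions studied in the theory of causality, and Lemma~\ref{lem-star} is a variant of the description of three-party process functions in \cite{BCRWZ}.

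\subsection{Contents}

Section~\ref{sec2} contains two elementary lemmas and the statement of Proposition~\ref{prop-main}. Section~\ref{sec3} derives all the results above from that proposition. Its two parts are proved in Sections~\ref{sec4} and~\ref{sec5}.

\section{Preliminaries}\label{sec2}

For $z\in\Z_M$, let $v_p(z)$ be the largest $j\le n_p$ such that $p^j\mid z$. Thus $v_p(z-z')$ is the least $\ell$ with $d_{p,\ell}(z)\ne d_{p,\ell}(z')$, and it equals $n_p$ if there is no such $\ell$. For $E\subseteq\Z_M$ and $L\mid M$, put
$$\C^L_v(E)=\{z\in E: z\equiv v\ (\mathrm{mod}\ L)\}.$$
Let $E(x)=\sum_{z\in E}x^z$, with representatives $0\le z<M$, and let $\Phi_s$ be the $s$-th cyclotomic polynomial. The first lemma is standard \cite{CM}.

\begin{lem}\label{lem-type}
If $A\oplus B=\Z_M$ and $(p,\ell)$ is a position, then $\Phi_{p^{\ell+1}}$ divides exactly one of $A(x)$ and $B(x)$.
\end{lem}

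\begin{proof}
It divides at least one, because $A(x)B(x)$ vanishes at every $M$-th root of unity other than $1$. Since $\Phi_{p^{\ell+1}}(1)=p$, the number of $\ell$ for which it divides $A(x)$ is at most the exponent of $p$ in $|A|$, and likewise for $B$. The two exponents add up to $n_p$.
\end{proof}

The \emph{type} of a factorization $(A,B)$ is the set
$$S=\{(p,\ell):\Phi_{p^{\ell+1}}\mid A(x)\}.$$
By the lemma, either factor determines the type. The \emph{own digits} of an element of $A$ are those at positions in $S$, and the own digits of an element of $B$ are those at positions outside $S$. The other digits are \emph{foreign}. If $(p,\ell)\in S$, then the factor $\sum_{d=0}^{p-1}\zeta^{dp^\ell e_p}$ of $E_S(\zeta)$ vanishes for $\zeta$ of order $p^{\ell+1}$. The same holds for $S^c$, so $(E_S,E_{S^c})$ has type $S$.

\begin{lem}\label{lem-shift}
Let $A\oplus B=\Z_M$.
\begin{itemize}
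\item[(i)] Suppose that $B$ is partitioned into sets $D_j$, and that $A+D_j+h_j=A+D_j$ for all $j$. Then the sets $D_j+h_j$ are pairwise disjoint, and their union forms with $A$ a factorization of the same type.
\item[(ii)] A function $c:B\to\{0,\ldots,p-1\}$ is admissible at $(p,\ell)$ if and only if every set $A+c^{-1}(d)$ is invariant under $H_{p,\ell}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The sums $A+(D_j+h_j)$ are direct and partition $\Z_M$, and $A$ is unchanged.

(ii) The sets $A+b'$, $b'\in B$, partition $\Z_M$. The set $A+b+H_{p,\ell}$ meets $A+b'$ exactly when $b-b'\in A-A+H_{p,\ell}$.
\end{proof}

The main work is in the following proposition.

\begin{prop}\label{prop-main}
Let $A\oplus B=\Z_M$ have type $S$.
\begin{itemize}
\item[(i)] If $(p,\ell)\in S$, then $A+\C^{p^{\ell+1}}_v(B)$ is invariant under $H_{p,\ell}$ for every $v$.
\item[(ii)] If the factorization has full rank and $\omega(|A|)\le3$, then $\omega(|A|)=3$. Moreover, after exchanging $A$ and $B$ if necessary, there are $b_0\in B$ and distinct primes $p,q,r$ dividing $M$ such that $\Phi_p\Phi_q\Phi_r\mid A(x)$ and every element of $B-b_0$ is divisible by at least two of $p,q,r$.
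\end{itemize}
\end{prop}

By symmetry, (i) also holds for $(p,\ell)\notin S$ with $A$ and $B$ exchanged.

\section{Proof of the main theorems}\label{sec3}

Here we assume Proposition~\ref{prop-main}. Theorem~\ref{thm-all} and Proposition~\ref{prop-crit} use only its part (i). They will be needed in Section~\ref{sec5} to prove part (ii).

\begin{proof}[Proof of Theorem~\ref{thm-all}]
By Lemma~\ref{lem-shift}, every pair in the procedure is a factorization of type $S$. Before the step at $(p,\ell)$, all elements of the factor to be shifted have digit $0$ there. The step changes this digit to the value of $c$ and changes no other digit. So the pair before the step, and the function $c$, can be read off from the pair after it. Since $S$ is the type of the final pair, no factorization arises twice.

Now let $(A,B)$ be any factorization, of type $S$. Consider a position $(p,\ell)$, say in $S$, and put $B_d=\{b\in B:d_{p,\ell}(b)=d\}$. This is a union of residue classes of $B$ modulo $p^{\ell+1}$. By Proposition~\ref{prop-main}\,(i), $A+B_d$ is invariant under $H_{p,\ell}$. By Lemma~\ref{lem-shift}, the disjoint union
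$$B'=\bigcup_{d=0}^{p-1}(B_d-dp^\ell e_p)$$
forms with $A$ a factorization of type $S$, and the function equal to $d$ on $B_d-dp^\ell e_p$ is admissible at $(p,\ell)$. Thus $B$ is a Szab\'o shift of the set $B'$ obtained by erasing this digit.

Erase the foreign digits in this way, in the reverse of the given order. We reach a factorization whose factors are contained in $E_S$ and $E_{S^c}$. By counting, it is $(E_S,E_{S^c})$. Hence $(A,B)$ arises from the procedure.

Finally, a set lies in a coset of a proper subgroup exactly when its digit at some position $(p,0)$ is constant. In the factor that owns $(p,0)$, this digit takes all values. In the other factor it takes the values of the function chosen at $(p,0)$.
\end{proof}

The proof shows that, in any factorization,
\begin{equation}\label{eq-graph}
\text{each string of own digits occurs in exactly one element of the factor.}
\end{equation}

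Sands \cite{Sands} proved that for distinct $(a,b),(a',b')\in A\times B$ there is a prime $p$ with $v_p(a-a')\ne v_p(b-b')$. We need to know in addition which of the two numbers is smaller.

\begin{prop}\label{prop-crit}
Let $A\oplus B=\Z_M$ have type $S$, and let $(a,b),(a',b')\in A\times B$ be distinct. Then there is a position $(p,\ell)$ such that either
\begin{equation}\label{eq-wA}
(p,\ell)\in S\quad\text{and}\quad v_p(a-a')=\ell<v_p(b-b'),
\end{equation}
or
\begin{equation}\label{eq-wB}
(p,\ell)\notin S\quad\text{and}\quad v_p(b-b')=\ell<v_p(a-a').
\end{equation}
\end{prop}

\begin{proof}
Suppose not. Take a prime $p\mid M$ and let $\ell=\min(v_p(a-a'),v_p(b-b'))$. If $\ell=n_p$, then $a+b\equiv a'+b'\pmod{p^{n_p}}$. Otherwise assume, by symmetry, that $(p,\ell)\in S$. Since \eqref{eq-wA} fails, $v_p(b-b')=\ell$. So the class $D$ of $B$ modulo $p^{\ell+1}$ containing $b'$ does not contain $b$. Translate $D$ by
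$$h=e_p(a+b-a'-b')\in H_{p,\ell},$$
and follow $b'$ to its new place $b'+h$. By Proposition~\ref{prop-main}\,(i) and Lemma~\ref{lem-shift}\,(i), we obtain a factorization of type $S$ in which the two pairs are still distinct. Their sums are now congruent modulo $p^{n_p}$, and no digit at another prime has changed.

Doing this for each prime in turn gives a factorization with two distinct pairs of equal sum, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-three}]
\emph{Sufficiency.} A Szab\'o pair is a factorization by Lemma~\ref{lem-shift}\,(i).

\emph{Necessity.} Apply Proposition~\ref{prop-main}\,(ii), which gives $\omega(|A|)=3$. Exchange the factors if it requires this, and replace $B$ by $B-b_0$. Then $B$ is the disjoint union of $D_0=B\cap pqr\Z_M$, which contains $0$, and the sets $\C^t_i(B)$ with $t\in\{p,q,r\}$ and $1\le i\le t-1$. Put
$$D_{t,i}=\C^t_i(B)-ie_t\subseteq pqr\Z_M.$$
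For each $t$, one of these sets is nonempty, because $B\not\subseteq t\Z_M$. Condition (III) is Proposition~\ref{prop-main}\,(i) at $(t,0)$. By Lemma~\ref{lem-shift}\,(i), $D_0$ and the sets $D_{t,i}$ are pairwise disjoint, and their union $B^\circ$ satisfies (I). Condition (IV) holds by construction.
\end{proof}

When $M$ has three prime factors, the factor $A$ is also constrained.

\begin{coro}\label{cor-three}
Let $M$ have exactly three prime factors $p,q,r$. Then $(A,B)$ is a full-rank factorization if and only if $(A,B)$ or $(B,A)$ is a Szab\'o pair. If $(A,B)$ is a Szab\'o pair, then $pqr$ divides both $|A|$ and $|B|$, and the image of $A$ in $\Z_{p^2}\times\Z_{q^2}\times\Z_{r^2}$ is a Cartesian product.
\end{coro}

\begin{proof}
Let $(A,B)$ be a Szab\'o pair of type $S$, with $B$ equal to the set in (IV). For $t\in\{p,q,r\}$, condition (I) gives $\Phi_t\nmid B^\circ(x)$, so $(t,0)\in S$. Thus $A$ meets every class modulo $t$, and $B$ meets at least two by (II). So the pair has full rank, and the first assertion follows from Theorem~\ref{thm-three}.

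Choose $b,b'\in B$ with $q\nmid b$ and $r\nmid b'$. Then $v_q(b-b')=v_r(b-b')=0$ and $\ell:=v_p(b-b')\ge1$. Let $a,a'\in A$ have the same own digits at the prime $p$, allowing $a=a'$, and apply Proposition~\ref{prop-crit}. Neither alternative can hold at $q$ or $r$, and \eqref{eq-wA} cannot hold at $p$. Hence $(p,\ell)$ is a position outside $S$, and $v_p(a-a')>\ell\ge1$. It follows that $p\mid |B|$, and that $a$ modulo $p^2$ depends only on the own digits of $a$ at $p$. The same holds for $q$ and $r$, and \eqref{eq-graph} completes the proof.
\end{proof}

Suppose that $M=(pqr)^2$ and $0\in A$. The corollary forces $|A|=|B|=pqr$. It also gives $A=U+V+W$, where $U\subseteq q^2r^2\Z_M$ is a complete residue system modulo $p$, and similarly for $V$ and $W$. By counting, $B^\circ=pqr\Z_M$. If $b\in D_{t,i}$, then $b+M/t\in B^\circ$, and $A+b+M/t\subseteq A+D_{t,i}$ by (III). So $D_{t,i}+M/t=D_{t,i}$. These are the conditions of \cite[Definition~1.1]{Dai}, and we recover the main theorem of that paper.

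\begin{proof}[Proof of Theorem~\ref{thm-four}]
We can write $m=m_1\cdots m_k$ and $n=n_1\cdots n_k$, with all $m_i,n_i>1$ and with the numbers $M_i=m_in_i$ pairwise coprime. To do so, use one index for each prime dividing both $m$ and $n$. Then use one index for each of as many disjoint pairs as possible, each consisting of a prime dividing only $m$ and a prime dividing only $n$. Give all remaining primes the first index. The $n_i$ are distinct, so we may assume that $n_k>k$.

Identify $\Z_{mn}$ with $\prod_i\Z_{M_i}$, and put
$$A=\prod_{i=1}^k\{0,\ldots,m_i-1\},\qquad Y=\prod_{i=1}^k\{0,\ldots,n_i-1\},\qquad \beta(y)=(m_iy_i)_{i=1}^k.$$
Then $A\oplus\beta(Y)=\Z_{mn}$. Consider the following boxes in $Y$, each listed with its set of free coordinates:
\begin{align*}
Q_0&=\{y_1=\cdots=y_{k-1}=1\},& J_0&=\{k\},\\
Q_i&=\{y_i=0,\ y_k=i\}\quad(1\le i\le k-1),& J_i&=\{1,\ldots,k-1\}\setminus\{i\},\\
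Q_k&=\{y_2=\cdots=y_k=0\},& J_k&=\{1\}.
\end{align*}
They are pairwise disjoint, since $k\ge3$. The set $A+\beta(Q_j)$ is invariant under translation in the coordinates in $J_j$. Let $B$ be obtained from $\beta(Y)$ by adding to each $\beta(Q_j)$ the indicator vector of $J_j$. By Lemma~\ref{lem-shift}\,(i), $A\oplus B=\Z_{mn}$.

If $J_j\cap J_{j'}=\emptyset$, we can choose points of $Q_j$ and $Q_{j'}$ that agree on $J_j\cup J_{j'}$. The corresponding elements of $B$ differ by $\pm1$ in each of these coordinates. Use $(j,j')=(0,i)$ for $1\le i\le k-1$, and $(j,j')=(k,1)$ for $i=k$. This gives, for every $i$, an element of $B-B$ coprime to $mn/M_i$. A divisor $d$ with $\omega(d)<k$ divides one of the numbers $mn/M_i$. Also $(1,\ldots,1)\in A-A$. This proves the first assertion, and taking $d$ prime shows that the rank is full.

In a Szab\'o pair, every element of the set in (IV) is divisible by two of $p,q,r$. So no difference of the second factor is coprime to $pqr$. For $k\ge4$, this excludes both $(A,B)$ and $(B,A)$.
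\end{proof}

The last argument equally excludes the variant of Definition~\ref{def-pair} with more than three directions.

\begin{proof}[Proof of Corollary~\ref{cor-sands}]
Part (i) follows from Theorems~\ref{thm-three} and~\ref{thm-four}.

For (ii), suppose that $\alpha$ primes divide $M$ at least twice and $\gamma$ primes divide it exactly once. The largest value of $\min(\omega(m),\omega(n))$ subject to $mn=M$ is $\alpha+\lfloor\gamma/2\rfloor$. This is at most $2$ exactly for the listed $M$.

For (iii), write $T=B+M\Z$, so that $A\oplus B=\Z_M$ after reduction modulo $M$. Here $M\ge|A|>1$, and $A$ generates $\Z_M$. By (i), $B\subseteq p\Z_M$ for some prime $p\mid M$. Hence $T\subseteq p\Z$. Also $\Phi_p\nmid B(x)$, so $\Phi_p\mid A(x)$ and $p\mid|A|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-periodic}]
(i) Put $n=n_p$ and $h=p^{n-1}e_p$. We may assume that $(p,n-1)\in S$. Let $A_i=\{a\in A:d_{p,n-1}(a)=i\}$. If $D$ is the class of $b\in B$ modulo $p^n$, then
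$$A_i+D=\{z\in A+D: d_{p,n-1}(z-b)=i\}.$$
By Proposition~\ref{prop-main}\,(i), $A+D$ is invariant under $h$. So $A_i+D=A_0+D+ih$, and we take the union over $D$.

(ii) Let $k=\omega(M)$. We use a theorem of {\L}ysakowska and Przes{\l}awski \cite{LP}: for $k\le6$, every partition of $\mathbb R^k$ into translates of $[0,1)^k$ contains a column, that is, all the cubes $s+j\mathbf u+[0,1)^k$, $j\in\Z$, for some $s$ and some coordinate unit vector $\mathbf u$.

Index the coordinates by the primes $p\mid M$. For $z\in\Z^k$, use \eqref{eq-graph} to define $(a(z),b(z))\in A\times B$ as follows: the own digit at $(p,n_p-1)$ is $z_p\bmod p$ for each $p$, and all other own digits are $0$. Encode the foreign digits of $a(z)$ and $b(z)$ at the prime $p$ injectively by a number $w_p(z)\in[0,1)$.

Let $z\ne z'$. We claim that $z_p\ne z'_p$ and $w_p(z)=w_p(z')$ for some $p$. This is clear if $z$ and $z'$ define the same pair. Otherwise apply Proposition~\ref{prop-crit}. The own digits differ at the position $(p,\ell)$ it provides. So $\ell=n_p-1$ and $z_p\ne z_p'$, and all foreign digits at $p$ agree. This proves the claim.

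The cubes $z+w(z)+[0,1)^k$ are therefore disjoint. They form a periodic family of density one, so they cover almost all of $\mathbb R^k$. As they are half-open, they cover all of it. A column in direction $p$ gives a line of points $z$ along which all foreign digits are constant. Hence the factor that owns $(p,n_p-1)$ contains a coset of $H_{p,n_p-1}$.
\end{proof}

\section{Proof of Proposition \ref{prop-main} {\rm (i)}}\label{sec4}

Put $n=n_p$ and $L=p^{\ell+1}$, and identify $\Z_M$ with $\Z_{p^n}\times K$, where $p\nmid|K|$. For $u,v\in\Z_L$, write $A^u=\C^L_u(A)$ and $B^v=\C^L_v(B)$. Let $\Gamma=p^\ell\Z_L$, a group of order $p$. For $E\subseteq\Z_M$, a $p^n$-th root of unity $\zeta$ and a character $\psi$ of $K$, put
$$E(\zeta,\psi)=\sum_{(s,k)\in E}\zeta^s\psi(k).$$
For a function $F$ on $K$, put $\widehat F(\psi)=\sum_kF(k)\psi(k)$.

We have $A(\zeta,\psi)B(\zeta,\psi)=0$ whenever $\zeta\ne1$. Since $p\nmid|K|$, Galois conjugation shows that
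\begin{equation}\label{eq-galois}
E(\zeta,\psi)=0\ \Longrightarrow\ E(\zeta',\psi)=0\quad\text{for all $\zeta'$ of the same order as $\zeta$.}
\end{equation}

\smallskip
\noindent\emph{Step 1: descent to $K$.} Let $\zeta$ have order greater than $L$, and suppose that $A(\zeta,\psi)=0$. If $\eta^L=1$, then $\zeta\eta$ has the same order as $\zeta$, so
$$0=A(\zeta\eta,\psi)=\sum_{u\in\Z_L}\eta^uA^u(\zeta,\psi).$$
Hence $A^u(\zeta,\psi)=0$ for all $u$. The same applies to $B$. So the Fourier transform of the direct sum $A^u+B^v$ vanishes whenever $\zeta^L\ne1$, and this set is invariant under $L\Z_{p^n}\times\{0\}$. Thus there are functions $t_{u,v}:K\to\{0,1\}$ with
\begin{equation}\label{eq-t}
A^u+B^v=\{(s,k): s\equiv u+v\ (\mathrm{mod}\ L),\ t_{u,v}(k)=1\}.
\end{equation}
These sets partition $\Z_M$, so
\begin{equation}\label{eq-diag}
\sum_{u+v=c}t_{u,v}(k)=1\qquad(c\in\Z_L,\ k\in K).
\end{equation}
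Summing $\psi(k)$ over \eqref{eq-t} gives
\begin{equation}\label{eq-that}
p^{n-\ell-1}\,\widehat t_{u,v}(\psi)=A^u(1,\psi)\,B^v(1,\psi).
\end{equation}

\smallskip
\noindent\emph{Step 2: rows and columns.} Let $\zeta$ have order $L$, and put $\Psi=\{\psi:A(\zeta,\psi)=0\}$. The trivial character lies in $\Psi$, because $(p,\ell)\in S$. If $\psi\in\Psi$, then by \eqref{eq-galois} the sum $\sum_u\eta^uA^u(1,\psi)$ vanishes for every $\eta$ of order $L$. So $u\mapsto A^u(1,\psi)$ is $\Gamma$-periodic. If $\psi\notin\Psi$, the same holds for $v\mapsto B^v(1,\psi)$. By \eqref{eq-that},
\begin{equation}\label{eq-per}
\widehat t_{u,v}(\psi)\text{ is $\Gamma$-periodic in $u$ if $\psi\in\Psi$, and in $v$ if $\psi\notin\Psi$.}
\end{equation}
Fourier inversion now gives
$$t_{u,v}+t_{u',v'}=t_{u,v'}+t_{u',v}\qquad(u-u'\in\Gamma,\ v-v'\in\Gamma).$$

Fix $k\in K$, and divide the matrix $(t_{u,v}(k))$ into $p\times p$ \emph{cells} $(u_0+\Gamma)\times(v_0+\Gamma)$. In each cell the entries have the form $\alpha(u)+\beta(v)$. They are all $0$ or $1$, so $\alpha$ or $\beta$ is constant. By \eqref{eq-diag}, no two ones have the same value of $u+v$. Therefore the ones in a nonzero cell fill a single \emph{row} ($u$ fixed) or a single \emph{column} ($v$ fixed) of that cell.

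\smallskip
\noindent\emph{Step 3: rows do not occur.} Fix $c\in\Z_L$ and a set $V$ of representatives of $\Z_L/\Gamma$. Define
$$F=\sum_{v\in V}\sum_{j\in\Gamma}t_{c-v-j,\,v}.$$
If $\psi\in\Psi$, then by \eqref{eq-per},
$$\widehat F(\psi)=p\sum_{v\in V}\widehat t_{c-v,v}(\psi).$$
If $\psi\notin\Psi$, then $\psi$ is nontrivial, and \eqref{eq-per} and \eqref{eq-diag} give
$$\widehat F(\psi)=\sum_{v\in V}\sum_{j\in\Gamma}\widehat t_{c-v-j,\,v+j}(\psi)=\sum_{k\in K}\psi(k)=0.$$
So $\widehat F(\psi)/p$ is always an algebraic integer. By Fourier inversion, so is the rational number $|K|F(k)/p$. Since $p\nmid|K|$, we conclude that $p\mid F(k)$ for every $k$.

On the other hand, $F(k)$ adds up one column from each cell on which $u+v\in c+\Gamma$. Every nonzero cell of this kind has a one with $u+v=c$. By \eqref{eq-diag}, exactly one of these cells is nonzero. If its ones filled a row, we would have $F(k)=1$, which is impossible.

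Since $c$ and $k$ are arbitrary, the ones in every nonzero cell fill a column. Hence $t_{u,v}$ is $\Gamma$-periodic in $u$. By \eqref{eq-t},
$$A+B^v=\{(s,k):t_{s-v,v}(k)=1\},$$
and this set is invariant under $p^\ell\Z_{p^n}\times\{0\}=H_{p,\ell}$. \qed

\section{Proof of Proposition \ref{prop-main} {\rm (ii)}}\label{sec5}

A function on a finite product of sets \emph{depends on} a variable if it takes different values at two points that differ only in that variable. A nonconstant function depends on at least one variable. Three functions $h_1,h_2,h_3$ on a common domain form a \emph{star} if there is a point $o$ such that, at every point, $h_i=h_i(o)$ for at least two indices $i$.

We first prove two combinatorial lemmas.

\begin{lem}\label{lem-star}
Let $h_1,h_2,h_3$ be nonconstant functions of $(z_1,z_2,z_3,\xi)\in Z_1\times Z_2\times Z_3\times\Xi$, with $h_i$ independent of $z_i$. Write $i\to j$ if $h_j$ depends on $z_i$. Assume that some relation $i\to j$ holds, and that for every ordering $(i,j,k)$ of $1,2,3$:
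\begin{itemize}
\item[(a)] if $h_j$ depends on $z_i$ on a slice $\{z_k=\zeta\}$, then $h_i$ is constant on that slice;
\item[(b)] it is not the case that $h_j$ is a function of $z_i$ alone, $h_k$ of $z_j$ alone, and $h_i$ of $z_k$ alone.
\end{itemize}
Then $i\to j$ for all $i\ne j$, and $h_1,h_2,h_3$ form a star.
\end{lem}

\begin{proof}
Suppose that $i\to j$. By (a), $h_i$ is constant on some slice $\{z_k=\zeta\}$. As $h_i$ is not constant, $k\to i$. Repeating the argument gives $j\to k$. So either all six relations hold, or exactly those of one cycle $i\to j\to k\to i$.

In the latter case $h_j$ is independent of $z_k$, so it depends on $z_i$ on every slice $\{z_k=\zeta\}$. By (a), $h_i$ is a function of $z_k$ alone. The same argument applies around the cycle and contradicts (b). Hence all six relations hold.

By (a), for all $k\ne i$ there is $\zeta_{k,i}$ such that $h_i$ is constant on $\{z_k=\zeta_{k,i}\}$. Slices in different directions meet. So there is a value $c_i$ such that $h_i=c_i$ on every slice $\{z_k=\zeta\}$, $k\neq i$, on which $h_i$ is constant. At a point $o$ with $(z_1,z_2,z_3)=(\zeta_{1,2},\zeta_{2,3},\zeta_{3,1})$, we have $h_i(o)=c_i$ for all $i$.

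Suppose that $h_i\ne c_i$ and $h_j\ne c_j$ at some point, with $i\ne j$. Replacing $z_i$ by $\zeta_{i,j}$ changes $h_j$ to $c_j$. Thus $h_j$ depends on $z_i$ on the slice $\{z_k=\zeta\}$ through that point. By (a), $h_i$ is constant on this slice. So it equals $c_i$ there, a contradiction.
\end{proof}

Now let $X=\prod_{i\in P}X_i$ and $Y=\prod_{s\in Q}Y_s$ be finite products of nonempty sets. Let $f_s$ $(s\in Q)$ be functions on $X$, and let $g_i$ $(i\in P)$ be functions on $Y$. A \emph{loop} is a pair of distinct points $(x,y),(x',y')$ of $X\times Y$ such that, for all $i\in P$ and $s\in Q$,
$$x_i\ne x'_i\ \Longrightarrow\ g_i(y)\ne g_i(y'),\qquad\qquad y_s\ne y'_s\ \Longrightarrow\ f_s(x)\ne f_s(x').$$

\begin{lem}\label{lem-loop}
Suppose that $|P|\le3$, that $Q\ne\emptyset$, that all $f_s$ and $g_i$ are nonconstant, and that there is no loop. Then $|P|=3$, and one of the following holds:
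\begin{itemize}
\item[(1)] the three functions $g_i$ form a star, and each depends on at least two variables;
\item[(2)] three of the functions $f_s$ form a star, and each depends on two variables.
\end{itemize}
\end{lem}

\begin{proof}
Let $I(s)$ be the set of $i$ such that $f_s$ depends on $x_i$. It is nonempty, so $P\ne\emptyset$. We have
\begin{equation}\label{eq-noloop}
i\in I(s)\ \Longrightarrow\ g_i\text{ is independent of }y_s,
\end{equation}
since otherwise a change of $x_i$ and $y_s$ alone would give a loop. In particular $|P|\ne1$. Let $z_i$ denote the collection of the variables $y_s$ with $I(s)=\{i\}$, and let $\xi$ denote the remaining ones.

We note a second source of loops. Let $\sigma$ be a permutation of $P$, and suppose that $g_{\sigma(i)}$ is a function of $z_i$ alone for each $i$. Change one variable $y_{s_i}$ in each $z_i$ so that all $g_{\sigma(i)}$ change. Change each $x_i$ so that $f_{s_i}$, a function of $x_i$ alone, changes. This is a loop. If $|P|=2$, then \eqref{eq-noloop} puts us in this situation, with $\sigma$ the transposition. So we may take $P=\{1,2,3\}$.

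\smallskip
\noindent\emph{Case 1: some $g_j$ depends on some $z_i$.} We apply Lemma~\ref{lem-star} to $h_i=g_i$, which is independent of $z_i$ by \eqref{eq-noloop}. Condition (b) was verified in the last paragraph. By symmetry, it suffices to check (a) for $(i,j,k)=(1,2,3)$.

By \eqref{eq-noloop}, on a slice $\{z_3=\zeta\}$,
\begin{itemize}
\item $g_2$ is a function of the variables $y_s$ with $I(s)=\{1\}$ or $\{1,3\}$, and
\item $g_1$ is a function of the variables $y_s$ with $I(s)=\{2\}$ or $\{2,3\}$.
\end{itemize}
Suppose that (a) fails on this slice. There, $g_2$ depends on some $y_s$ with $I(s)=\{1\}$, and $g_1$ depends on some $y_{s'}$ with $2\in I(s')\subseteq\{2,3\}$. The two collections of variables are disjoint. So there are $y,y'$, differing only at $s$ and $s'$, between which both $g_1$ and $g_2$ change. Also $f_s$ is a nonconstant function of $x_1$, and $f_{s'}$ is a function of $(x_2,x_3)$ that depends on $x_2$. So there are $x,x'$, differing only at $1$ and $2$, between which both $f_s$ and $f_{s'}$ change. This is a loop. Hence (a) holds, and Lemma~\ref{lem-star} gives (1).

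\smallskip
\noindent\emph{Case 2: no $g_j$ depends on any $z_i$.} By \eqref{eq-noloop}, $g_i$ is a function of the variables $y_s$ with $I(s)=P\setminus\{i\}$. Choose such an index $s_i$ for which $g_i$ depends on $y_{s_i}$, and put $h_i=f_{s_i}$. The functions $g_i$ involve disjoint collections of variables. So, for any $J\subseteq P$, we can change all $g_i$ with $i\in J$ by changing only the variables $y_{s_i}$ with $i\in J$. As there is no loop,
\begin{equation}\label{eq-proc}
\text{for all $x\ne x'$ there is $i$ with $x_i\ne x'_i$ and $h_i(x)=h_i(x')$.}
\end{equation}
Apply Lemma~\ref{lem-star} to these $h_i$, with variables $x_1,x_2,x_3$ and with $\Xi$ a point. If (a) failed, we could change $x_i$ and $x_j$ alone so that both $h_i$ and $h_j$ change. If (b) failed, we could change all three variables so that all three functions change. Both contradict \eqref{eq-proc}. This gives (2).
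\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-main}\,(ii)]
Let $P$ be the set of primes dividing $|A|$, and let $Q$ be the set of primes dividing $M$. For $t\in Q$, let $X_t$ be the set of digit strings indexed by the positions $(t,\ell)\in S$, and let $Y_t$ be the set of those indexed by the positions $(t,\ell)\notin S$. The set $X_t$ has more than one element exactly when $t\in P$. By \eqref{eq-graph}, the own digits give bijections
$$a:\prod_{t\in Q}X_t\to A,\qquad b:\prod_{t\in Q}Y_t\to B.$$
We identify the first product with $X=\prod_{t\in P}X_t$. Define the data for Lemma~\ref{lem-loop} as follows.
\begin{itemize}
\item If $(t,0)\in S$, so that $t\in P$, put $\widetilde Y_t=Y_t$, $\ f_t=x_t$ and $g_t=b(y)\bmod t$.
\item If $(t,0)\notin S$, put $\widetilde Y_t=Y_t\times\{0,1\}$, with elements $(y_t,\varepsilon_t)$, and $f_t=a(x)\bmod t$. If moreover $t\in P$, put $g_t=\varepsilon_t$.
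\end{itemize}
The $f_t$ are functions on $X$, and the $g_t$ are functions on $\widetilde Y=\prod_{t\in Q}\widetilde Y_t$. All of them are nonconstant, because the factorization has full rank.

Suppose that $(x,\widetilde y),(x',\widetilde y')$ is a loop, and let $y,y'$ be obtained by omitting the $\varepsilon_t$. If $x=x'$, then no $f_t$ changes, and so $\widetilde y=\widetilde y'$. Therefore $x\ne x'$. We claim that for every $t$ with $(x_t,y_t)\ne(x'_t,y'_t)$,
\begin{equation}\label{eq-change}
\begin{cases}
b(y)\not\equiv b(y')\pmod t&\text{if }(t,0)\in S,\\
a(x)\not\equiv a(x')\pmod t&\text{if }(t,0)\notin S.
\end{cases}
\end{equation}
In the first case, a change of $y_t$ forces a change of $f_t=x_t$. So $x_t$ changes in any event, and hence $g_t$ changes. In the second case, a change of $x_t$ forces a change of $g_t=\varepsilon_t$. So $(y_t,\varepsilon_t)$ changes in any event, and hence $f_t$ changes. This proves \eqref{eq-change}.

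Apply Proposition~\ref{prop-crit} to $(a(x),b(y))$ and $(a(x'),b(y'))$, and let $(t,\ell)$ be the position it provides. Suppose that \eqref{eq-wA} holds. Then $x_t\ne x'_t$ and $b(y)\equiv b(y')\pmod t$. If $(t,0)\notin S$, then $\ell\ge1$, and so also $a(x)\equiv a(x')\pmod t$. In either case \eqref{eq-change} is contradicted. The alternative \eqref{eq-wB} is symmetric. So there is no loop.

By Lemma~\ref{lem-loop}, $\omega(|A|)=3$, and (1) or (2) holds. In case (1), no $g_t$ equals $\varepsilon_t$, which depends on just one variable. Hence $(t,0)\in S$ for the three primes $t\in P$, and the residues of the elements of $B$ modulo these primes form a star. In case (2), none of the three functions $f_t$ equals $x_t$, for the same reason. Hence $(t,0)\notin S$ for the three primes concerned, and the residues of the elements of $A$ modulo these primes form a star. In this case we exchange $A$ and $B$. Taking for $b_0$ the element of $B$ given by the point $o$ of the star completes the proof.
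\end{proof}

\end{document}
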